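\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\H{\mathcal H}
\def\K{\mathcal K}
\def\O{\mathcal O}
\def\X{\mathscr X}
\def\d{\mathrm d}
\def\e{\mathrm e}
\def\Pc{P_{\rm c}}
\def\Pp{P_{\rm p}}
\def\id{\mathrm{id}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Dispersive estimates and threshold properties for Schr\"odinger operators on the lattice $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For Schr\"odinger operators on $\Z^d$, $d\ge2$, with a polynomially decaying potential of arbitrary size, we prove that the continuous part of the evolution decays from $\ell^1$ to $\ell^\infty$ at the free rate $|t|^{-d/3}$ if and only if the decaying solutions at the two edges of the band are $O(|x|^{-5d/6})$. No condition is needed at the embedded thresholds.
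\end{abstract}

\section{Introduction}

This paper is about the time decay of solutions of the discrete Schr\"odinger equation with a potential. A. Stefanov and P. G. Kevrekidis showed in \cite{SK05} that the free evolution on $\Z^d$ maps $\ell^1$ to $\ell^\infty$ with a norm of exact order $|t|^{-d/3}$. The problem is to decide when this estimate survives the addition of a decaying potential. For $d=1$, it was solved in \cite{PS08,CT09,EKT15}. Its analogue on $\R^d$ is also well understood, with or without obstructions at zero energy (see for instance \cite{JSS91,ES04,EG13,GG15}).

On $\Z^d$ with $d\ge2$, the saddle points of the symbol create thresholds inside the continuous spectrum, and less is known. Decay in weighted $\ell^2$-spaces was proved in \cite{KKV08} for generic finitely supported potentials on $\Z^2$. Uniform resolvent bounds are studied in \cite{TT19}, the threshold singularities of the free resolvent in \cite{IJ19}, and threshold states for $d\ge3$ in \cite{NT20}. Expansions of the perturbed resolvent at all thresholds were recently obtained for $d=3$ in \cite{CHY26}, with dispersive estimates as one of the motivations. To our knowledge, the sharp $\ell^1\to\ell^\infty$ estimate has remained open for $d\ge2$. We prove it here in all these dimensions, under a condition which is both necessary and sufficient.

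Let us describe the result. We consider $H=H_0+V$ in $\ell^2(\Z^d)$, where $H_0$ is the discrete Laplacian, with spectrum $[0,4d]$, and where $V$ is real and satisfies
\begin{equation}\label{hypV}
|V(x)|\le{\rm Const.}\,\langle x\rangle^{-\beta}\quad\hbox{for some }\beta>3d+6,
\qquad\langle x\rangle:=(1+|x|^2)^{1/2}.
\end{equation}
We write $\Pc$ for the projection on the continuous subspace of $H$. By an \emph{edge state} we mean a solution of $H\psi=0$ or of $H\psi=4d\,\psi$ which tends to $0$ at infinity. Our main result (Theorem \ref{thm_main}) is the equivalence
$$
\big\|\e^{-itH}\Pc\big\|_{\ell^1\to\ell^\infty}\le{\rm Const.}\,\langle t\rangle^{-d/3}
\quad\Longleftrightarrow\quad
\hbox{every edge state is }O\big(|x|^{-5d/6}\big).
$$
The condition on the right always holds if $d\ge12$. In each dimension $2\le d\le11$ it can fail, but only for a discrete set of coupling constants. Nothing is assumed about embedded eigenvalues or about the embedded thresholds $4,8,\ldots,4d-4$. For $d\ge3$, the proof also applies to other functions of $H$, and gives for example the rate $|t|^{-7/6}$ for the Klein--Gordon equation with a potential on $\Z^3$ (Theorem \ref{thm_Phi} and Corollary \ref{cor}).

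Our treatment of embedded thresholds comes from the work of S. Richard and R. Tiedra de Aldecoa on a half-space with a periodic boundary condition \cite{RT14}, which builds on the inversion scheme of A. Jensen and G. Nenciu \cite{JN01}. One inverts a Birman--Schwinger operator along a decreasing sequence of kernels. The sign of its imaginary part forces these kernels to decouple from the open channels, and self-adjointness stops the procedure. On the lattice, decoupling means that a Fourier transform vanishes on the Fermi surface. This is used throughout Section \ref{sec_spectral}; for $d\ge3$, a closely related statement on the absence of resonances at embedded thresholds is in \cite{NT20}. The idea is decisive for $d=2$. There, the four momenta responsible for the rate $|t|^{-2/3}$ lie exactly on the Fermi surface of the embedded threshold, where the resolvent diverges logarithmically, and no logarithm can be lost.

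Two other devices are borrowed. Eigenvalues are moved out of the band by adding their projection to $H$, as in \cite{AHS89}. In Section \ref{sec_decay}, products of resolvents are treated as convolutions in time and inverted by Wiener's argument, as in \cite{BG12}. That the moments of threshold states govern the decay rate is familiar on $\R^d$, see \cite{EG13,GG15}.

We have not tried to optimize the exponent in \eqref{hypV}. When the condition on edge states fails, our results identify the best decay exponent only if it is larger than $1$.

\section{Discrete Laplacian}

In this section, we fix the notation and collect the properties of the free operator. Let $d\ge2$, $\H:=\ell^2(\Z^d)$, and $(H_0\psi)(x):=\sum_{|y-x|=1}\big(\psi(x)-\psi(y)\big)$. We set $\hat g(\xi):=\sum_xg(x)\e^{-ix\cdot\xi}$ and give $\T^d:=(\R/2\pi\Z)^d$ its normalized measure. Then $H_0$ becomes the multiplication by
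$$
h(\xi):=\sum_{j=1}^d(2-2\cos\xi_j).
$$
The critical points of $h$ form the set $\{0,\pi\}^d$ and are non-degenerate. They are saddle points, except for the extrema $0$ and $\boldsymbol\pi:=(\pi,\ldots,\pi)$. The set of thresholds is $\tau:=\{0,4,\ldots,4d\}$, the Fermi surfaces are $\Sigma_\lambda:=h^{-1}(\lambda)$, and $R_0(z):=(H_0-z)^{-1}$. Conjugation by $(-1)^{x_1+\cdots+x_d}$ turns $H_0+V$ into $4d-(H_0-V)$, so arguments about the edges are written only for the edge $0$. We write $A\lesssim B$ for $A\le{\rm Const.}\,B$, and scalar products are linear in the second argument.

We also fix a real function $\Phi\in C^\infty(\R)$ with $\Phi'>0$ and an exponent $\gamma\in[2/3,d/2]$, and we set
$$
m:=\min\big\{2,\lfloor d/2-\gamma\rfloor\big\}.
$$
The main case is $\Phi=\id$ and $\gamma=d/3$.

\subsection{Free evolution}

Let $K_t(x-y)$ be the kernel of $\e^{-it\Phi(H_0)}$, and let $\omega(t,x):=\sum_y\langle y\rangle^{-d-1}|K_t(x-y)|$. An expansion in Fourier series gives
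\begin{equation}\label{smooth}
\bigg|\int_{\T^d}\e^{i(x\cdot\xi-t\Phi(h))}b(\xi)\,\d\xi\bigg|\lesssim\|b\|_{C^{d+1}}\,\omega(t,x).
\end{equation}
If $\Phi=\id$, then $|K_t(x)|=\prod_j|J_{x_j}(2t)|$. The Bessel functions satisfy the classical bounds
$$
|J_l(s)|\lesssim\min\big\{\langle s\rangle^{-1/3},|s^2-l^2|^{-1/4}\big\},\quad l\in\Z,~s>0.
$$
These follow from van der Corput's lemma \cite[Ch.~VIII]{Ste93} for the phase $l\xi+s\cos\xi$ (for the second bound with $|l|\le2s$, cut the circle where $4s\cos^2\xi=|s-|l||$). H\"older's inequality for two or three of the factors then shows that, for $\Phi=\id$ and uniformly in $x$ and $s>0$,
\begin{equation}\label{omega}
\omega(t,x)\lesssim\langle t\rangle^{-d/3}
\qquad\hbox{and}\qquad
\int_s^{2s}\omega(t,x)\,\d t\lesssim
\begin{cases}1&\hbox{if }d=2,\\ s^{-1/2}&\hbox{if }d\ge3.\end{cases}
\end{equation}

Edge states have Fourier transforms which are singular at the extrema. To include them, we let $\X$ be the space of sequences $g$ such that $\hat g$ is a function of class $C^{d+3}$ outside $\{0,\boldsymbol\pi\}$ and
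$$
\|g\|_\X:=\max_{|\alpha|\le d+3}\,\sup_\xi\,\dist\big(\xi,\{0,\boldsymbol\pi\}\big)^{m+|\alpha|}\,|\partial^\alpha\hat g(\xi)|<\infty.
$$
Since $2m<d$, one has $\X\subset\H$.

\begin{Lemma}\label{lem_free}
The following bounds are uniform for $g,g'$ in the unit ball of $\X$ and $x\in\Z^d$.
\begin{enumerate}
\item[(a)] $\big|\big(\e^{-it\Phi(H_0)}g\big)(x)\big|\lesssim\langle t\rangle^{-(d-m)/2}+\omega(t,x)$. The term $\omega$ can be omitted if $\hat g$ is supported in a small fixed neighbourhood of $\{0,\boldsymbol\pi\}$.
\item[(b)] $\big|\big\langle g,\e^{-it\Phi(H_0)}g'\big\rangle\big|\lesssim\langle t\rangle^{m-d/2}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) By \eqref{smooth}, we may assume that $\hat g$ is supported close to $0$. The Hessian of $\Phi(h)$ is non-degenerate there. So, for a fixed smooth cutoff $\vartheta$ equal to $1$ on $\supp\hat g$, stationary phase gives $\int\e^{i(x\cdot\xi-t\Phi(h))}\vartheta\,\d\xi=O(\langle t\rangle^{-d/2})$ uniformly in $x$. Split $\hat g$ smoothly into pieces supported where $|\xi|\asymp r$, with $r$ dyadic. The Fourier coefficients of such a piece have $\ell^1$-norm $O(r^{-m})$. Its contribution is therefore at most a constant times
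$$
r^{-m}\min\big\{r^d,\langle t\rangle^{-d/2}\big\}\le\langle t\rangle^{-(d-m)/2}.
$$
For all but a bounded number of values of $r$, one has $|x-t\nabla(\Phi\circ h)|\gtrsim|t|r$ on the support. Integration by parts then gives the bound $r^{d-m}(1+|t|r^2)^{-d-1}$, whose sum over $r$ is $O(\langle t\rangle^{-(d-m)/2})$.

(b) Split $\overline{\hat g}\hat g'$ according to the dyadic distance $r$ to the critical set. Integration by parts bounds each piece by $r^{d-2m}(1+|t|r^2)^{-d-1}$, and the claim follows by summation.
\end{proof}

\subsection{Functions vanishing on a Fermi surface}

The next lemma converts decoupling from the open channels into spatial decay. It holds at the embedded thresholds as well as between them.

\begin{Lemma}\label{lem_div}
Let $\lambda\in(0,4d)$, and let $b\in C^k(\T^d)$ vanish on $\Sigma_\lambda$.
\begin{enumerate}
\item[(a)] If $k=2$, then $|b|\lesssim\|b\|_{C^2}|h-\lambda|$, with a constant independent of $\lambda$.
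\item[(b)] If $k\ge3$, then $b/(h-\lambda)$ extends to an element of $C^{k-3}(\T^d)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Let $\|b\|_{C^2}=1$. By compactness, it suffices to work near a point $(\xi_0,\lambda_0)\in\T^d\times[0,4d]$. The claim is clear unless $h(\xi_0)=\lambda_0$ and $\nabla h(\xi_0)=0$. In that case, Morse coordinates $\zeta=(p,q)$ give $\pm(h-\lambda)=|p|^2-|q|^2-\nu$. Since $\lambda\in(0,4d)$, the sign can be chosen so that $\nu\ge0$ and $p$ has at least one component.

If $\nu>0$, then $b$ vanishes at the points $\pm\sqrt\nu\,(e_i,0)$ and $\pm\sqrt\nu\,(\sqrt2e_1,e_j)$, and Taylor's formula gives $|\nabla b(0)|\lesssim\sqrt\nu$. If $\nu=0$, then $\xi_0$ is a saddle point, the cone $|p|=|q|$ spans $\R^d$, and $\nabla b(0)=0$. In both cases $|\nabla b(\zeta)|\lesssim|\zeta|+\sqrt\nu$. Now move $p$ radially until $|p|^2=\nu+|q|^2$. With $\varrho:=|p|+(\nu+|q|^2)^{1/2}$, this segment has length $|h-\lambda|/\varrho$, it ends on $\Sigma_\lambda$, and $|\nabla b|\lesssim\varrho$ along it.

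(b) Near a regular point of $\Sigma_\lambda$, the quotient is $C^{k-1}$ by Hadamard's lemma. Near a saddle point in $\Sigma_\lambda$, write $h-\lambda=Q(\zeta):=|p|^2-|q|^2$. Since $b$ vanishes on each line of the cone $Q=0$, so does its Taylor polynomial of degree $k-1$. This polynomial is a multiple of $Q$. Indeed, its remainder modulo $Q$ is affine in $p_1$, and has two distinct roots whenever $|q|^2>\sum_{i\ge2}p_i^2$. The Taylor remainder $b_1$ also vanishes on the cone, and $|\partial^\alpha b_1|\lesssim|\zeta|^{k-|\alpha|}$ for $|\alpha|\le k$. Hadamard's lemma on rescaled dyadic shells gives $|\partial^\alpha(b_1/Q)|\lesssim|\zeta|^{k-2-|\alpha|}$ for $|\alpha|\le k-1$. Thus $b_1/Q$ is $C^{k-3}$.
\end{proof}

\section{Spectral analysis of $\boldsymbol H$}\label{sec_spectral}

From now on, $H=H_0+V$ with $V$ real and satisfying \eqref{hypV}. We first study the eigenvalues and the edge states, and then invert the Birman--Schwinger operator on the whole band.

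\subsection{Eigenvalues and edge states}

\begin{Lemma}\label{lem_pp}
The projection $\Pp:=1-\Pc$ has finite rank. The eigenfunctions of $H$ with eigenvalue in $(0,4d)$ belong to $\X$.
\end{Lemma}

\begin{proof}
If $\psi(0)=0$, summation along a path gives
\begin{equation}\label{path}
|\psi(x)|^2\le\big(|x_1|+\cdots+|x_d|\big)\langle\psi,H_0\psi\rangle.
\end{equation}
Hence $\langle\psi,H\psi\rangle>0$ for all $\psi\ne0$ vanishing on a large fixed ball. So the spectral subspace of $H$ for $(-\infty,0]$ is finite-dimensional, and the same holds for $[4d,\infty)$.

Let $\psi\in\H$ satisfy $H\psi=\lambda\psi$ with $\lambda\in(0,4d)$. Then $(h-\lambda)\hat\psi=-\widehat{V\psi}\in C^{d+6}(\T^d)$. As $\hat\psi$ is square integrable, $\widehat{V\psi}$ vanishes at the regular points of $\Sigma_\lambda$, which are dense in $\Sigma_\lambda$. Lemma \ref{lem_div} gives $\psi\in\X$ and
$$
\|\psi\|\lesssim\|\widehat{V\psi}\|_{C^2}\lesssim\|\langle x\rangle^{-1}\psi\|,
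$$
uniformly in $\lambda$. Since $\langle x\rangle^{-1}$ is a compact operator, no infinite orthonormal family satisfies this bound.
\end{proof}

For an edge state $\psi$ at $0$, let $n\in\{0,1,2\}$ be the minimum of $2$ and the order of vanishing of $\widehat{V\psi}$ at $\xi=0$. For a function $\phi$ on $\R^d$, set $\phi_R(x):=\phi(x/R)$, $x\in\Z^d$.

\begin{Lemma}\label{lem_edge}
Let $\psi$ be an edge state at $0$. Then $d+n\ge3$ and $\hat\psi=-\widehat{V\psi}/h$. One has $\psi=O(|x|^{2-d-n})$, and the first differences of $\psi$ are $O(|x|^{1-d-n})$. Moreover, the following conditions are equivalent, and imply that $\psi\in\X$:
\begin{enumerate}
\item[(a)] $\psi=O(|x|^{-d/2-\gamma})$,
\item[(b)] $\langle\phi_R,\psi\rangle=O(R^{d/2-\gamma})$ as $R\to\infty$, for each $\phi\in C^\infty_{\rm c}(\R^d\setminus\{0\})$,
\item[(c)] $2-n\le d/2-\gamma$.
\end{enumerate}
\end{Lemma}

\begin{proof}
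Let $\theta\in C^\infty_{\rm c}(\R^d)$ be equal to $1$ near $0$. If $d=2$, then $H_0\theta_R$ is bounded in $\ell^1$ and supported where $|x|\asymp R$. So $\langle\theta_R,V\psi\rangle=-\langle H_0\theta_R,\psi\rangle\to0$, that is, $n\ge1$. Thus $d+n\ge3$ in all cases, and $\widehat{V\psi}/h$ is integrable. The sum of $\psi$ and of the inverse Fourier transform of this function is harmonic and tends to $0$, so it vanishes. It follows that $|\partial^\alpha\hat\psi|\lesssim|\xi|^{n-2-|\alpha|}$ for $|\alpha|\le d+3$. A dyadic decomposition gives
$$
|\psi(x)|\lesssim\sum_rr^{d+n-2}(1+r|x|)^{-d-3}\lesssim\langle x\rangle^{2-d-n},
$$
and a first difference brings one more factor $r$. In particular, (c) implies (a) and $\psi\in\X$.

Clearly (a) implies (b). It remains to deduce (c) from (b) when $n\le1$. Let $p\ne0$ be the term of degree $n$ in the Taylor expansion of $\widehat{V\psi}$ at $0$. Poisson summation and a change of scale give
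$$
\lim_{R\to\infty}R^{n-2}\langle\phi_R,\psi\rangle=-(2\pi)^{-d}\int_{\R^d}\overline{\hat\phi(\xi)}\,p(\xi)|\xi|^{-2}\,\d\xi.
$$
The function $p(\xi)|\xi|^{-2}$ is not a polynomial, so its inverse Fourier transform is not supported at the origin. The limit is therefore nonzero for some $\phi$, and (c) follows.
\end{proof}

We can now show that time decay, even of the diagonal matrix elements alone, forces the condition
\begin{equation}\label{E}
\hbox{every edge state of $H$ is }O\big(|x|^{-d/2-\gamma}\big).
\end{equation}

\begin{Proposition}\label{prop_nec}
If $\langle\delta_x,\e^{-it\Phi(H)}\Pc\delta_x\rangle=O(|t|^{-\gamma})$ for each $x\in\Z^d$, then \eqref{E} holds.
\end{Proposition}

\begin{proof}
In this proof the constants may depend on $x$.

(i) Let $\nu_x$ be the spectral measure of $\Pc\delta_x$, which is supported in $[0,4d]$. Choose $\rho\in C^\infty_{\rm c}(\R)$ with $\rho\ge0$ on $[0,\infty)$ and $\rho\ge1$ on $[0,1]$. By changing $\rho$ on $(-\infty,0)$, we make its moments of order at most $d$ vanish. Then $|s|^{-\gamma}\hat\rho(s)$ is integrable, and Fourier inversion gives $\int\rho\big((\Phi(\lambda)-\Phi(0))/\varepsilon\big)\,\d\nu_x(\lambda)\lesssim\varepsilon^\gamma$. Hence $\nu_x([0,\varepsilon])\lesssim\varepsilon^\gamma$. For $0<\gamma'\le\gamma$, an integer $k>\gamma'/2$ and $R\ge1$, we deduce that $\int(1+R^2\lambda)^{-2k}\,\d\nu_x\lesssim R^{-2\gamma'}$, and so
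\begin{equation}\label{lowenergy}
|(\Pc f)(x)|\lesssim R^{-\gamma'}\big\|(1+R^2H)^kf\big\|,\quad f\in\H.
\end{equation}

(ii) Let $\psi$ be an edge state at $0$, and take $\theta$ as in the previous proof. The bounds of Lemma \ref{lem_edge} and the equality $H(\theta_R\psi)=[H_0,\theta_R]\psi$ give $\|(1+R^2H)\theta_R\psi\|\lesssim R^{1/2}$. By \eqref{lowenergy} with $\gamma'=2/3$ and $k=1$, the sequence $\Pc(\theta_R\psi)$ tends to $0$ pointwise. So $\psi$ is a pointwise limit of elements of the finite-dimensional space $\Pp\H$, and thus belongs to it.

(iii) Let $\phi\in C^\infty_{\rm c}(\R^d\setminus\{0\})$ and $k:=\lfloor\gamma/2\rfloor+1$. Since $2k\le\beta$, one has $\|(1+R^2H)^k\phi_R\|\lesssim R^{d/2}$. For fixed $x$ and large $R$ one has $\phi_R(x)=0$, and therefore
$$
(\Pp\phi_R)(x)=-(\Pc\phi_R)(x)=O(R^{d/2-\gamma}).
$$
The values at a suitable finite set of points define a norm on $\Pp\H$. Hence $\langle\phi_R,\psi\rangle=\langle\Pp\phi_R,\psi\rangle=O(R^{d/2-\gamma})$, and Lemma \ref{lem_edge} applies.
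\end{proof}

\subsection{The Birman--Schwinger operator}

We assume \eqref{E} from here to the end of Section \ref{sec_two}. Let $P$ be the projection on the eigenfunctions of $H$ with eigenvalue in $[0,4d]$, and set $c:=4d+1$. The operator $H':=H+cP$ agrees with $H$ on $\Pc\H$. It has finitely many eigenvalues, none of which lies in $[0,4d]$.

Let $v:=|V|^{1/2}$, and let $u$ be the sign of $V$, with $u=1$ where $V=0$. We define
$$
\K:=\H\oplus P\H,\qquad G\psi:=\big(v\psi,\sqrt c\,P\psi\big),\qquad U:=u\oplus1,\qquad M(z):=U+GR_0(z)G^*.
$$
The operator $G$ is compact, and $G^*:\K\to\X$ is bounded by \eqref{hypV} and Lemmas \ref{lem_pp} and \ref{lem_edge}. Since $H'=H_0+G^*UG$, the operator $M(z)$ is invertible for $z\notin\sigma(H')$, and
\begin{equation}\label{resolvent}
(H'-z)^{-1}=R_0(z)-R_0(z)G^*M(z)^{-1}GR_0(z).
\end{equation}
For $f\in\K$ and $g:=G^*f$, one has
\begin{equation}\label{imag}
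\im\big\langle f,M(\lambda+i\varepsilon)f\big\rangle=\int_{\T^d}\frac{\varepsilon\,|\hat g|^2}{(h-\lambda)^2+\varepsilon^2}\,\d\xi.
\end{equation}
If $\lambda\in(0,4d)$ and this quantity tends to $0$ as $\varepsilon\searrow0$, then $\hat g$ vanishes at each regular point of $\Sigma_\lambda$, and thus on $\Sigma_\lambda$.

\begin{Lemma}\label{lem_inj}
Let $\lambda\in[0,4d]$ and $f\in\K$. If $M(\lambda+i\varepsilon)f\to0$ as $\varepsilon\searrow0$, then $f=0$.
\end{Lemma}

\begin{proof}
Set $z:=\lambda+i\varepsilon$, $g:=G^*f$ and $\psi_\varepsilon:=-R_0(z)g$. Then
$$
G\psi_\varepsilon=Uf-M(z)f\to Uf\qquad\hbox{and}\qquad(H'-z)\psi_\varepsilon=-G^*UM(z)f\to0.
$$
The projection $P$ commutes with $H'$, and $H'\ge4d+1$ on $P\H$. Hence $P\psi_\varepsilon\to0$. It follows that $f=(f_0,0)$, $g=vf_0$ and $\hat g\in C^{d+3}(\T^d)$.

We claim that $\hat g/(h-\lambda)$ is square integrable. For $\lambda\in(0,4d)$, this follows from \eqref{imag} and Lemma \ref{lem_div}(a). Let $\lambda=0$. Then $\hat g/h$ is integrable: this is clear for $d\ge3$, while for $d=2$ the limit of \eqref{imag} is a positive multiple of $|\hat g(0)|^2$, so that $\hat g(0)=0$. Thus $\psi_\varepsilon$ converges pointwise to the sequence $\psi$ with $\hat\psi=-\hat g/h$, which tends to $0$ at infinity. As $v\psi=uf_0$, one has $H\psi=0$. So $\psi\in\X\subset\H$ by \eqref{E} and Lemma \ref{lem_edge}, and the claim is proved.

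By dominated convergence, $\psi_\varepsilon$ converges in $\H$ to a solution $\psi$ of $H'\psi=\lambda\psi$. Therefore $\psi=0$ and $f=UG\psi=0$.
\end{proof}

Since $M(z)-U$ is compact, the lemma shows that $M(\lambda):=M(\lambda+i0)$ is invertible at each $\lambda\in[0,4d]$ where this limit exists in norm. If $d/2-m>1$, this covers the whole band. Indeed, Lemma \ref{lem_free}(b) with $\Phi=\id$ and the formula
\begin{equation}\label{laplace}
R_0(z)=i\int_0^\infty\e^{itz}\e^{-itH_0}\,\d t,\quad\im z>0,
\end{equation}
then show that $M$ is norm continuous on the closed upper half-plane.

\subsection{Resolvent expansions in dimension two}

In this subsection $d=2$, so that $m=0$. For $\lambda_0\in\tau$ and a weight $w$, we write $F\in\O(w)$ if
$$
\|F^{(j)}(z)\|\lesssim w(z)\,|z-\lambda_0|^{-j},\quad j=0,1,2,
$$
for $z\ne\lambda_0$ close to $\lambda_0$ with $\im z\ge0$. With the principal branch of the logarithm, we set $L:=-\log(-z)$ if $\lambda_0=0$, $L:=-i\log(z-4)$ if $\lambda_0=4$, and $L:=\log(z-8)$ if $\lambda_0=8$.

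\begin{Lemma}\label{lem_exp}
The function $M$ extends continuously from the upper half-plane to $\R\setminus\tau$, where it is of class $C^2$. Near each $\lambda_0\in\tau$,
$$
M(z)=LN+M_0+\O\big(|z-\lambda_0|^{1/2}\big),
$$
with $N\ge0$ of finite rank and $M_0-U$ compact. If $\lambda_0\in\{0,8\}$, then $M_0$ is self-adjoint. If $\lambda_0=4$, then $\ker N$ consists of the vectors $f$ such that $\widehat{G^*f}$ vanishes at both saddle points.
\end{Lemma}

\begin{proof}
We have to study $\int\overline{\hat g}\hat g'(h-z)^{-1}\d\xi$ for $g=G^*f$ and $g'=G^*f'$, uniformly in unit vectors $f,f'$. We use repeatedly that the Cauchy transform $F$ of a density in $C^3_{\rm c}(\R)$ is $C^2$ up to the real axis, with $|F^{(j)}(z)|\lesssim\langle z\rangle^{-1-j}$ for $j\le2$. This proves the first claim, and reduces the second one to a neighbourhood of each critical point $p\in\Sigma_{\lambda_0}$.

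In the coordinates $\zeta_j:=2\sin\big((\xi_j-p_j)/2\big)$, one has $h-\lambda_0=Q(\zeta)=\pm\zeta_1^2\pm\zeta_2^2$. By Lemma \ref{lem_edge}, $\hat g=g_0+g_1$, where $g_0$ is a quadratic form divided by $|\zeta|^2$ and $|\partial^\alpha g_1|\lesssim|\zeta|^{1-|\alpha|}$ for $|\alpha|\le3$. At a saddle point, $g_0$ is the constant $\hat g(p)$. The localized amplitude, Jacobian included, is thus $a_0\,\theta(|\zeta|)+a_1$. Here $a_0:=(2\pi)^{-2}\overline{g_0}g_0'$, $\theta$ is a cutoff equal to $1$ near $0$, and $a_1$ has compact support and obeys the same bounds as $g_1$.

After a change of scale, the dyadic piece of $a_1$ at distance $r$ contributes $rF_r\big((z-\lambda_0)/r^2\big)$, where the $F_r$ are Cauchy transforms as above with uniform bounds. The sum over $r$ is $\sum_rrF_r(0)+\O(|z-\lambda_0|^{1/2})$.

For $\Psi(z):=\int a_0\theta(|\zeta|)(Q-z)^{-1}\d\zeta$, the homogeneity of $a_0$ gives
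$$
2z\Psi'(z)=\int_{\R^2}\frac{a_0\,|\zeta|\,\theta'(|\zeta|)}{Q-z}\,\d\zeta=:F(z),
$$
and $F$ is smooth up to the real axis. Hence $\Psi(z)=\frac12F(0)\log z+{\rm Const.}+\O(|z|)$. If $Q=\pm|\zeta|^2$, then $F(0)=\mp\int_{\mathbb S^1}a_0$. At a saddle point, the principal value vanishes by the symmetry $\zeta_1\leftrightarrow\zeta_2$, and $F(0)=-2\pi ia_0$. This proves the expansion and the properties of $N$. Finally, $M_0-U$ is a norm limit of compact operators, and $M(z)$ is self-adjoint for real $z\notin[0,8]$, where $L$ is real near the edges.
\end{proof}

For $\lambda_0=4$, we introduce the two successive kernels of the scheme of \cite{JN01,RT14}. Let $S_0$ be the orthogonal projection on $\ker N$. The operator $S_0M_0S_0$ is Fredholm of index $0$ in $S_0\K$, and we let $S_1\le S_0$ be the orthogonal projection on its kernel.

\begin{Proposition}\label{prop_inv}
Near each $\lambda_0\in\tau$, one has $M^{-1}\in\O(|z-\lambda_0|^{-\varepsilon})$ for all $\varepsilon>0$. For $\lambda_0=4$, one has in addition:
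\begin{enumerate}
\item[(a)] $\widehat{G^*f}$ vanishes on $\Sigma_4$ for each $f\in S_1\K$,
\item[(b)] $M^{-1}\in\O(|L|)$, $(1-S_1)M^{-1}\in\O(1)$ and $(1-S_1)M^{-1}(1-S_0)\in\O(|L|^{-1})$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We first regard $L$ as a free complex variable and study $Y(L):=(LN+M_0)^{-1}$.

(i) Let $\lambda_0\in\{0,8\}$. If $(iN+M_0)f=0$, then $\langle f,Nf\rangle=0$, so $Nf=M_0f=0$ and $f=0$ by Lemma \ref{lem_inj}. Thus $Y(i)$ exists. Since $N$ has finite rank, $Y$ is a rational function. In particular, it is defined and polynomially bounded for large $|L|$.

(ii) Let $\lambda_0=4$ and $f\in S_1\K$. Then $M(4+i\varepsilon)f\to M_0f$ and $\langle f,M_0f\rangle=0$, so \eqref{imag} gives (a). By Lemma \ref{lem_div}(a), applied after a cutoff near $\Sigma_4$, the function $\widehat{G^*f}/(h-4)$ is bounded. So $M(4+i\varepsilon)f$ and $M(4+i\varepsilon)^*f$ have the same limit, that is, $M_0f=M_0^*f$. With $B:=M_0S_1$, we obtain
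$$
S_1M_0=B^*\qquad\hbox{and}\qquad S_0M_0S_1=0=S_1M_0S_0.
$$
It follows that $A:=(S_0-S_1)M_0(S_0-S_1)$ is injective, hence invertible, in $(S_0-S_1)\K$. Moreover, $B$ maps $S_1\K$ into $(1-S_0)\K$, injectively by Lemma \ref{lem_inj}. This injectivity ends the iteration. Indeed, with $D:=L^{-1/2}(1-S_0)+(S_0-S_1)+L^{1/2}S_1$, one has
$$
D(LN+M_0)D=\Lambda+O(|L|^{-1/2}),\qquad\Lambda:=N+B+B^*+A.
$$
If $f\in(1-S_0)\K$ and $f'\in S_1\K$ satisfy $Nf+Bf'=0$ and $B^*f=0$, then $\langle f,Nf\rangle=0$, whence $f=0$ and $f'=0$. Both spaces are finite-dimensional, so $\Lambda$ is invertible. Therefore $Y$ is holomorphic for large $|L|$, and $L^{-1}Y(L)\to S_1\Lambda^{-1}S_1$. Its Laurent series is thus
\begin{equation}\label{laurent}
Y(L)=L\,S_1\Lambda^{-1}S_1+Y_0(1/L),\quad\hbox{with $Y_0$ holomorphic near $0$.}
\end{equation}

(iii) In both cases, Lemma \ref{lem_exp} and a Neumann series bound $M(z)^{-1}$ by a power of $|L|$. The identity $(M^{-1})'=-M^{-1}M'M^{-1}$ then gives the first claim, and the second resolvent identity gives $M^{-1}-Y(L)\in\O(|z-\lambda_0|^{1/4})$. So the first two bounds in (b) follow from \eqref{laurent}. For the third one, we write
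$$
(1-S_1)M^{-1}LN=(1-S_1)-(1-S_1)M^{-1}(M-LN)\in\O(1),
$$
and use that $N$ is invertible in $(1-S_0)\K$.
\end{proof}

\section{Decay of the evolution}\label{sec_decay}

We now turn the information on $M^{-1}$ into estimates in time. We set $\Gamma_y(z):=GR_0(z)\delta_y$, and we write $f\cdot f':=\langle\overline f,f'\rangle$ for the bilinear product on $\K$. Since $G$ and $H_0$ commute with complex conjugation, $M(z)$ is symmetric for this product. The boundary values $\Gamma_y(\lambda)$ exist on $\R\setminus\tau$ for the same reasons as those of $M$.

Let $\chi\in C^\infty_{\rm c}(\R;\R)$ be equal to $1$ on $[0,4d]$, with support so close to $[0,4d]$ that it contains no eigenvalue of $H'$. Then $\e^{-it\Phi(H)}\Pc=\e^{-it\Phi(H')}\chi(H')$. The spectral measure of $H'$ does not charge $\tau$, so Stone's formula and \eqref{resolvent} give
$$
\big\langle\delta_x,\e^{-it\Phi(H)}\Pc\delta_y\big\rangle=K_t(x-y)-\frac1{2\pi i}\Big(I_{xy}(t)-\overline{I_{xy}(-t)}\Big),
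$$
with
\begin{equation}\label{defI}
I_{xy}(t):=\int_\R\e^{-it\Phi(\lambda)}\chi(\lambda)\,\Gamma_x(\lambda)\cdot M(\lambda)^{-1}\Gamma_y(\lambda)\,\d\lambda.
\end{equation}
It remains to bound $I_{xy}$. All the constants below are independent of $x$ and $y$. The \emph{transform} of a function $F$ is the function $\check F$ such that $F(E)=\int_\R\e^{isE}\check F(s)\,\d s$. Products correspond to convolutions, so the norm $\|F\|_W:=\int\|\check F(s)\|\,\d s$ is submultiplicative.

\subsection{Decay estimates: dimensions three and higher}

\begin{Proposition}\label{prop_high}
Assume \eqref{E}. Suppose either that $\gamma>1$ and $\sup_x|K_t(x)|\lesssim\langle t\rangle^{-\gamma}$, or that $d=3$, $\gamma=1$ and $\Phi=\id$. Then $|I_{xy}(t)|\lesssim\langle t\rangle^{-\gamma}$.
\end{Proposition}

\begin{proof}
(i) In both cases $\sigma:=d/2-m$ satisfies $\sigma>1$ and $\sigma\ge\gamma$. Also, $\omega(t,x)\lesssim\langle t\rangle^{-\gamma}$ and $\int\omega(t,x)\,\d t\lesssim1$, by \eqref{omega} in the second case. We take $E:=\Phi(\lambda)$ as the variable, and use the identity
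$$
(h-\lambda-i0)^{-1}=\Phi'(\lambda)\big(\Phi(h)-E-i0\big)^{-1}+\rho(h,\lambda),
$$
where $\rho$ is smooth. Let $\widetilde\chi$ be a smooth cutoff equal to $1$ near $\supp\chi$. Formula \eqref{laplace} for $\Phi(H_0)$ and Lemma \ref{lem_free} show that the transform of $\widetilde\chi M$ is $O(\langle s\rangle^{-\sigma})$, that the transform of $\widetilde\chi\Gamma_y$ is $O(\langle s\rangle^{-\gamma})$, and that $\|\widetilde\chi\Gamma_y\|_W\lesssim1$.

(ii) We show that the transform of $\chi M^{-1}$ is $O(\langle s\rangle^{-\sigma})$. By a partition of unity, it is enough to work near $E_0=\Phi(\lambda_0)$ with $\lambda_0\in\supp\chi$. Set $F:=M(\lambda_0)^{-1}\widetilde\chi M$ and $Z(E):=\theta\big((E-E_0)/\delta\big)\big(1-F(E)\big)$, with $\theta$ a cutoff equal to $1$ near $0$. Since $F(E_0)=1$,
$$
\|Z\|_W\le\int_\R\|\check F(s)\|\,\big\|\check\theta-\check\theta(\,\cdot-\delta s)\big\|_{L^1}\,\d s\le\tfrac12
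$$
for a small fixed $\delta$. Moreover, $\check Z(s)=O(\langle s\rangle^{-\sigma})$. In a $k$-fold convolution evaluated at $s$, one of the variables has modulus at least $|s|/k$. Hence $\|\check Z^{*k}(s)\|\lesssim k^{1+\sigma}2^{-k}\langle s\rangle^{-\sigma}$. Since $M^{-1}=\sum_{k\ge0}Z^kM(\lambda_0)^{-1}$ near $E_0$, the claim follows.

(iii) The smooth Jacobian $\d\lambda/\d E$ does not affect these bounds. So $I_{xy}$ is a convolution of three functions, each of which is bounded in $L^1$ and is $O(\langle s\rangle^{-\gamma})$. One of the three variables has modulus at least $|t|/3$, and this gives the result.
\end{proof}

\subsection{Decay estimates: dimension two}\label{sec_two}

We now take $d=2$, $\Phi=\id$ and $\gamma=2/3$. The three factors in \eqref{defI} need no longer have integrable transforms, and we decompose the energy dyadically around the embedded threshold.

Write $\chi=\chi_0+\chi_4+\chi_8$, with $\chi_0$ and $\chi_8$ supported close to $0$ and $8$, and $\chi_4\in C^\infty_{\rm c}\big((0,8)\big)$. Set
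$$
T(E):=\chi_4(4+E)M(4+E)^{-1}\qquad\hbox{and}\qquad a_y(s):=i\,1_{s>0}\,G\e^{-is(H_0-4)}\delta_y.
$$
By \eqref{laplace}, $a_y$ is the transform of $\widetilde\Gamma_y(E):=\Gamma_y(4+E)$. Lemma \ref{lem_free}(a) and \eqref{omega} give
\begin{equation}\label{abound}
\|a_y(s)\|\lesssim\langle s\rangle^{-2/3}\qquad\hbox{and}\qquad\int_s^{2s}\|a_y(s')\|\,\d s'\lesssim1.
\end{equation}
Choose a real $\eta\in C^\infty_{\rm c}(\{1/2<|E|<2\})$ such that the functions $\eta_\mu:=\eta(\,\cdot\,/\mu)$, $\mu\in2^\Z$, satisfy $\sum_\mu\eta_\mu^2=1$ on $\R\setminus\{0\}$. Only the values $\mu\le8$ occur below, and we set $w_\mu:=1+|\log\mu|$. If $F$ is supported where $|E|\asymp\mu$ and $\|F^{(j)}\|\le C\mu^{-j}$ for $j\le2$, then
\begin{equation}\label{symbol}
\|\check F(s)\|\lesssim C\mu(1+\mu|s|)^{-2}\qquad\hbox{and}\qquad\|F\|_W\lesssim C.
\end{equation}
Summing over $\mu$ and using Proposition \ref{prop_inv}, we see that the transforms of $T$, $\chi_0M^{-1}$ and $\chi_8M^{-1}$ are $O(\langle s\rangle^{-9/10})$. Since $a_y\in L^p$ for all $p>1$ by \eqref{abound}, the convolutions below converge absolutely and correspond to products.

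The first lemma shows that the logarithms of $M^{-1}$ and $\Gamma_y$ cancel, except in the range of $S_1$.

\begin{Lemma}\label{lem_early}
One has $\|\eta_\mu T\widetilde\Gamma_y\|_W\lesssim w_\mu^2$ and $\|\eta_\mu(1-S_1)T\widetilde\Gamma_y\|_W\lesssim1$.
\end{Lemma}

\begin{proof}
Let $\widetilde\chi\in C^\infty_{\rm c}\big((0,8)\big)$ be equal to $1$ near $\supp\chi_4$, and set $F(E):=G\widetilde\chi(H_0)R_0(4+E+i0)\delta_y$. The difference $\widetilde\Gamma_y-F$ is smooth near $\supp T$, uniformly in $y$, so its contribution is controlled by Proposition \ref{prop_inv}(b) and \eqref{symbol}. Writing $F=(1-S_0)F+S_0F$ and using the same two results, we see that it suffices to prove
\begin{equation}\label{goal}
\|S_0F\|_W\lesssim1\qquad\hbox{and}\qquad\|\eta_\mu F\|_W\lesssim w_\mu.
\end{equation}

One has $\check F=i\,1_{s>0}\,k$ with $k(s):=G\widetilde\chi(H_0)\e^{-is(H_0-4)}\delta_y$. The scalar products of $k(s)$ with unit vectors are oscillatory integrals as in \eqref{smooth}, with amplitudes $b$ which are bounded in $C^5$ and vanish near the extrema. Thus $\|k(s)\|\lesssim\omega(s,y)$. For $s\le|y|/10$ the phase is not stationary, and $\|k(s)\|\lesssim\langle y\rangle^{-1}$. So \eqref{omega} gives
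\begin{equation}\label{k1}
\int_0^{s_0}\|k(s)\|\,\d s\lesssim1+\log\big(s_0/\langle y\rangle\big),\quad s_0\ge\langle y\rangle.
\end{equation}
For $S_0k(s)$ and $k'(s)$, the amplitudes also vanish at the saddle points. They can therefore be written as $b_1\partial_1h+b_2\partial_2h$, with $b_1,b_2$ bounded in $C^4$. One integration by parts and \eqref{smooth} give $\|S_0k(s)\|+\|k'(s)\|\lesssim\langle y\rangle s^{-1}\omega(s,y)$, whence
\begin{equation}\label{k2}
\int_{s_0}^\infty\big(\|S_0k(s)\|+\|k'(s)\|\big)\,\d s\lesssim\langle y\rangle/s_0.
\end{equation}
The choice $s_0=\langle y\rangle$ proves the first bound in \eqref{goal}. For the second one, take $s_0=8\langle y\rangle/\mu$. The part $1_{0<s<s_0}k$ has $L^1$-norm $O(w_\mu)$ by \eqref{k1}. The part $1_{s>s_0}k$ tends to $0$ at infinity, and so has total variation $O(\mu)$ by \eqref{k2}. Since $\check\eta_\mu$ has a primitive of $L^1$-norm $O(\mu^{-1})$, the convolution of this part with $\check\eta_\mu$ is bounded in $L^1$.
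\end{proof}

Let $t\ge1$. Fix $\theta\in C^\infty_{\rm c}\big((1/8,4)\big)$ equal to $1$ on $[1/4,2]$, and set $b_x(s):=\theta(s/t)a_x(s)$. The second lemma shows that the bound $t^{-2/3}$ can be summed over the energy scales. It also shows that the range of $S_1$, being decoupled from $\Sigma_4$, decays faster. We write $b_x\cdot S_1$ for the linear form $f\mapsto b_x\cdot S_1f$.

\begin{Lemma}\label{lem_late}
One has
$$
\sum_{\mu\le8}\|\check\eta_\mu*b_x\|_{L^\infty}+\sum_{\mu\le8}w_\mu^2\,\|\check\eta_\mu*(b_x\cdot S_1)\|_{L^\infty}\lesssim t^{-2/3}.
$$
\end{Lemma}

\begin{proof}
(i) If $\kappa$ is supported in $(0,4t)$, then $\|\check\eta_\mu*\kappa\|_{L^\infty}\lesssim\min\{1,\mu t\}\|\kappa\|_{L^\infty}$. So a term of size $O(t^{-5/6})$ contributes $O\big(t^{-5/6}\log^3(2t)\big)$ to either sum, and can be discarded.

For a unit vector $f$ and $g:=G^*f$, one has
$$
b_x(s)\cdot f=i\,\theta(s/t)\int_{\T^2}\e^{i(x\cdot\xi-s(h-4))}\hat g(\xi)\,\d\xi.
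$$
Suppose that an amplitude $a$ is supported in a rectangle on which $|\cos\xi_j|\gtrsim r$ for one index $j$. The phase is a sum of functions of one variable. Writing $a$ as the integral of $\partial_1\partial_2a$ and applying van der Corput's lemma in each variable, we obtain for $s\asymp t$
\begin{equation}\label{vdc}
\bigg|\int_{\T^2}\e^{i(x\cdot\xi-sh)}a\,\d\xi\bigg|\lesssim\|\partial_1\partial_2a\|_{L^1}A_r,
\qquad A_r:=t^{-1/3}(tr)^{-1/2}.
\end{equation}
Together with Lemma \ref{lem_free}(a) near the extrema, this shows that the region away from the four points $q=(\pm\pi/2,\pm\pi/2)$ contributes $O(t^{-5/6})$.

(ii) Near each point $q$, we use a smooth partition of unity at the scales $r=2^jt^{-1/3}\le1$, $j\ge0$. The piece $b_{x,r}$ corresponds to $|\xi-q|\le r$ if $j=0$, and to $r/4\le|\xi-q|\le r$ otherwise. We claim that
$$
\|b_{x,r}\|_{L^\infty}\lesssim A_r,\qquad\|b_{x,r}'\|_{L^\infty}\lesssim rA_r,\qquad
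\sup_E\bigg\|\int_\R\e^{isE}b_{x,r}(s)\,\d s\bigg\|\lesssim r.
$$
For $j=0$, the first bound is given by the area $r^2=A_r$. For $j\ge1$, it follows from \eqref{vdc} after splitting the annulus into finitely many pieces. The second bound holds because $h(q)=4$, so that the factor $h-4$ gains a factor $r$, and because $t^{-1}\le r$. For the third one, the norm is at most a constant times $\int_{|\xi-q|\le r}t\langle t(E+4-h)\rangle^{-2}\d\xi$, and $\nabla h\ne0$ on this disc.

These bounds imply that
$$
\sum_\mu\|\check\eta_\mu*b_{x,r}\|_{L^\infty}\lesssim\sum_\mu\min\big\{\mu r,A_r,rA_r/\mu\big\}\lesssim A_r\big(1+\log(r^2/A_r)\big).
$$
Since $A_r=2^{-j/2}t^{-2/3}$ and $r^2/A_r=2^{5j/2}$, the sum over $j$ is $O(t^{-2/3})$.

(iii) If $f\in S_1\K$, then $\hat g(q)=0$ by Proposition \ref{prop_inv}(a). The amplitudes in (ii) thus gain a factor $r$, and $\|b_x\cdot S_1\|_{L^\infty}\lesssim t^{-5/6}+\sum_rrA_r\lesssim t^{-5/6}$. By (i), this controls the second sum.
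\end{proof}

\begin{Proposition}\label{prop_two}
Assume \eqref{E}, with $d=2$, $\gamma=2/3$ and $\Phi=\id$. Then $|I_{xy}(t)|\lesssim|t|^{-2/3}$ for $|t|\ge1$.
\end{Proposition}

\begin{proof}
(i) Consider the contribution of $\chi_0$, and let $\widetilde\chi$ be a cutoff supported close to $0$ and equal to $1$ near $\supp\chi_0$. The transform of $G\widetilde\chi(H_0)R_0(\,\cdot+i0)\delta_y$ is $O(\langle s\rangle^{-1})$ by Lemma \ref{lem_free}(a). The rest of $\Gamma_y$ is smooth near $\supp\chi_0$, uniformly in $y$. The contribution is thus a convolution of three functions which are $O(\langle s\rangle^{-9/10})$, and so it is $O(|t|^{-7/10})$. The same holds for $\chi_8$.

(ii) The contribution of $\chi_4$ has modulus $2\pi|(a_x*\check T*a_y)(t)|$. We put $b_x:=0$ if $t\le-1$, and $c_x:=a_x-b_x$ for both signs of $t$. Then
\begin{equation}\label{four}
a_x*\check T*a_y=c_x*\check T*c_y+b_x*\check T*a_y+a_x*\check T*b_y-b_x*\check T*b_y.
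\end{equation}
If $s\in\supp c_x$ and $s'\in\supp c_y$, then $|t-s-s'|\ge(|t|+s+s')/3$. By \eqref{abound}, the first term at time $t$ is at most a constant times
$$
|t|^{-7/10}\int_0^\infty\|a_x(s)\|\langle s\rangle^{-1/10}\,\d s\int_0^\infty\|a_y(s')\|\langle s'\rangle^{-1/10}\,\d s'\lesssim|t|^{-7/10}.
$$
In the second term, we insert $\sum_\mu\eta_\mu^2=1$ and $1=(1-S_1)+S_1$. This bounds it by
$$
\sum_{\mu\le8}\Big(\|\check\eta_\mu*b_x\|_{L^\infty}\big\|\eta_\mu(1-S_1)T\widetilde\Gamma_y\big\|_W
+\|\check\eta_\mu*(b_x\cdot S_1)\|_{L^\infty}\big\|\eta_\mu T\widetilde\Gamma_y\big\|_W\Big),
$$
which is $O(t^{-2/3})$ by Lemmas \ref{lem_early} and \ref{lem_late}. Since $T$ is symmetric, the third term is the second one with $x$ and $y$ exchanged. The fourth term is estimated like the second one, with Lemma \ref{lem_early} replaced by the bounds $\|b_y\|_{L^1}\lesssim1$, $\|\eta_\mu(1-S_1)T\|_W\lesssim1$ and $\|\eta_\mu T\|_W\lesssim w_\mu$. These come from \eqref{abound}, Proposition \ref{prop_inv}(b) and \eqref{symbol}.
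\end{proof}

\subsection{Characterization of the free decay rate}

We now drop the standing assumption \eqref{E} and combine the preceding propositions.

\begin{Theorem}\label{thm_main}
Let $d\ge2$, and let $V$ be real and satisfy \eqref{hypV}. Then the following are equivalent:
\begin{enumerate}
\item[(a)] $\|\e^{-itH}\Pc\|_{\ell^1\to\ell^\infty}\lesssim\langle t\rangle^{-d/3}$ for $t\in\R$,
\item[(b)] $\langle\delta_x,\e^{-itH}\Pc\delta_x\rangle=O(|t|^{-d/3})$ for each $x\in\Z^d$,
\item[(c)] every edge state of $H$ is $O(|x|^{-5d/6})$.
\end{enumerate}
They hold for every such $V$ if $d\ge12$.
\end{Theorem}

\begin{proof}
Take $\Phi=\id$ and $\gamma=d/3$. Clearly (a) implies (b), and (b) implies (c) by Proposition \ref{prop_nec}. If (c) holds, then (a) follows from \eqref{omega} and Propositions \ref{prop_high} and \ref{prop_two}, the case $|t|\le1$ being trivial. By Lemma \ref{lem_edge}, (c) means that $2-n\le d/6$ for all edge states, which is automatic for $d\ge12$.
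\end{proof}

\begin{Remark}
(a) The rate is optimal for every $V$. Indeed, $\e^{-itH}\Pc-\e^{-itH_0}$ is compact, so $\langle\delta_{x+y},\e^{-itH}\Pc\delta_y\rangle\to K_t(x)$ as $|y|\to\infty$. The norm in Theorem \ref{thm_main}(a) is thus at least the free one.

(b) At the edge $0$, condition (c) asks that $\sum_xV(x)\psi(x)=0$ if $6\le d\le11$, and that in addition $\sum_xxV(x)\psi(x)=0$ if $2\le d\le5$. It fails for $3\le d\le11$ if $V=-\big(\int h^{-1}\d\xi\big)^{-1}\delta_0$, with $\hat\psi=h^{-1}$. It fails for $d=2$ if $V=-4(\delta_0+\delta_{e_1})$, with $\hat\psi=(1-\e^{-i\xi_1})h^{-1}$.

(c) The set of $\kappa\in\R$ for which $H_0+\kappa V$ has a nonzero edge state is discrete. Indeed, edge states at $0$ for distinct values of $\kappa$ are orthogonal both for the form $\int h|\hat\psi|^2$ and for the form $\sum V|\psi|^2$. On the span of those with $0<\pm\kappa\le\kappa_0$, one thus has $\int h|\hat\psi|^2\le\kappa_0\sum|V||\psi|^2$, and \eqref{path} shows that this span is finite-dimensional.
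\end{Remark}

Propositions \ref{prop_nec} and \ref{prop_high} also give the following statement for other rates and other dispersion relations.

\begin{Theorem}\label{thm_Phi}
Let $V$ be real and satisfy \eqref{hypV}, let $\Phi\in C^\infty(\R;\R)$ with $\Phi'>0$, and let $1<\gamma\le d/2$ be such that $\|\e^{-it\Phi(H_0)}\|_{\ell^1\to\ell^\infty}\lesssim\langle t\rangle^{-\gamma}$. Then $\|\e^{-it\Phi(H)}\Pc\|_{\ell^1\to\ell^\infty}\lesssim\langle t\rangle^{-\gamma}$ if and only if every edge state of $H$ is $O(|x|^{-d/2-\gamma})$.
\end{Theorem}

For example, if $7\le d\le11$ and condition (c) of Theorem \ref{thm_main} fails, then the best exponent for $\e^{-itH}\Pc$ is $d/2-2$. We end with two further consequences.

\begin{Corollary}\label{cor}
Assume that the equivalent conditions of Theorem \ref{thm_main} hold.
\begin{enumerate}
\item[(a)] If $q,r\ge2$, $\frac1q+\frac d{3r}\le\frac d6$ and $(q,r,d)\ne(2,\infty,3)$, then $\|\e^{-itH}\Pc\psi\|_{L^q(\R;\ell^r)}\lesssim\|\psi\|$.
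\item[(b)] If $d=3$, then $\big\|\e^{-it\sqrt{H+1}}\Pc\big\|_{\ell^1\to\ell^\infty}\lesssim\langle t\rangle^{-7/6}$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Point (a) is the theorem of M. Keel and T. Tao \cite[Thm.~1.2]{KT98}, applied to the family $\e^{-itH}\Pc$, which is bounded on $\ell^2$ and has the decay $\langle t\rangle^{-d/3}$. For (b), the bound $\|\e^{-it\sqrt{H_0+1}}\|_{\ell^1\to\ell^\infty}\lesssim\langle t\rangle^{-7/6}$ on $\Z^3$ is proved in \cite{CI21}. By Lemma \ref{lem_edge}, all edge states have $n=2$ and are $O(|x|^{-3})$. So Theorem \ref{thm_Phi} applies with $\gamma=7/6$ and $\Phi(\lambda)=\sqrt{\lambda+1}$ near $[0,12]$.
\end{proof}

\end{document}
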